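# Torsion and positive scalar curvature bordism for arbitrary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Piazza and Schick showed that torsion in the fundamental group of a spin manifold of dimension $4k+3\ge7$ with positive scalar curvature yields infinitely many bordism classes of such metrics. We prove that, for every group, an explicit part of the homology of the centralizers of torsion elements injects into the rational positive scalar curvature bordism group. Injectivity persists modulo automorphisms. This removes the Baum–Connes hypothesis from the bound of Xie, Yu and Zeidler. It also proves the Xie–Yu conjecture on the moduli group in dimensions $4k+3$, for spin diffeomorphisms. Finally, we show that Lott's delocalized eta invariants always converge under positive scalar curvature.

## 1. Introduction

Write psc for positive scalar curvature. Let $\mathrm{Pos}_m(\Gamma)$ be Stolz's bordism group of closed psc spin $m$-manifolds with a map to $B\Gamma$, and put
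$$\mathcal K_m(\Gamma)=\ker\big(\mathrm{Pos}_m(\Gamma)\to\Omega^{\rm spin}_m(B\Gamma)\big).$$

Let $M$ be a closed connected psc spin manifold of dimension $m\ge5$ with fundamental group $\Gamma$. Then $\mathcal K_m(\Gamma)$ acts freely and transitively on the bordism classes of psc metrics on $M$ [PS, Proposition 2.4]. After a base metric is chosen, the concordance classes form a group $P(M)$, isomorphic to Stolz's $R^{\rm spin}_{m+1}(B\Gamma)$ [XYZ].

A *spin diffeomorphism* preserves the orientation and the spin structure. These have finite index in $\mathrm{Diff}(M)$. We define the *moduli group* $\widetilde P(M)$ of [XY] using spin diffeomorphisms $\varphi$: it is the quotient of $P(M)$ by all differences $[g]-[\varphi^*g]$.

Let $T$ be the set of nontrivial elements of finite order in $\Gamma$, with the conjugation action. Let $Z_h$ be the centralizer of $h$, and put
$$\mathcal H_d=H_d(\Gamma;\mathbb Q[T])=\bigoplus_{(h)\subset T}H_d(Z_h;\mathbb Q).$$
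Inversion on $T$ splits $\mathcal H_d$ into eigenspaces $\mathcal H_d^\pm$. Define
$$V_m(\Gamma)=\bigoplus_{j\ge0}\big(\mathcal H^+_{m-3-4j}\oplus\mathcal H^-_{m-5-4j}\big).$$
Let $N_{\rm fin}(\Gamma)$ be the number of distinct orders of elements of $T$.

### Previous results

* Piazza and Schick [PS, Theorem 1.3], extending Botvinnik and Gilkey [BG], treat $m\equiv3\pmod4$ and $T\neq\emptyset$. They obtain infinitely many bordism classes modulo diffeomorphisms. Their higher rank bounds, and their results for $m\equiv1\pmod 4$, require conjugacy classes of polynomial growth.
* Following Weinberger and Yu [WY], Xie and Yu [XY] conjectured that $\operatorname{rank}\widetilde P(M)\ge N_{\rm fin}(\Gamma)$ for odd $m$. They obtained this for groups that are strongly finitely embeddable into Hilbert space, and the bound $1$ for general groups with torsion. For $m\equiv1\pmod4$, see the correction to [WY] in [XYZ].
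* Extending [BZ], Xie, Yu and Zeidler [XYZ] proved that $\operatorname{rank}\mathrm{Pos}_m(\Gamma)\ge\dim V_m(\Gamma)$ **if the Baum–Connes assembly map of $\Gamma$ is rationally injective**. Results modulo diffeomorphisms for special classes of groups are in [PSZ].

A counterexample to the reduced strong Novikov conjecture has recently been announced; see the introduction of [M2].

### New results

**Theorem A.** *For every discrete group $\Gamma$ and every $m\ge3$ there is an injective linear map*
$$\Lambda\colon V_m(\Gamma)\to\mathcal K_m(\Gamma)\otimes\mathbb Q,$$
*natural for injective group homomorphisms. For every subgroup $A\le\operatorname{Aut}\Gamma$, the induced map of coinvariants $V_m(\Gamma)_A\to(\mathrm{Pos}_m(\Gamma)\otimes\mathbb Q)_A$ is also injective.*

**Corollary B.** *Let $M$ be as above, with no hypothesis on $\Gamma$. Let $A$ be the group of automorphisms of $\Gamma$ induced by spin diffeomorphisms.*

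1. *We have $\operatorname{rank}P(M)\ge\dim V_m(\Gamma)+\sum_{j\ge0}\dim H_{m+1-4j}(\Gamma;\mathbb Q)$.*
2. *There are psc metrics on $M$, indexed by a free abelian group of rank $\dim V_m(\Gamma)_A$, that are pairwise non-bordant even after pullback by spin diffeomorphisms. Moreover $\operatorname{rank}\widetilde P(M)\ge\dim V_m(\Gamma)_A$.*
3. *If $m\equiv3\pmod4$, then $\operatorname{rank}\widetilde P(M)$ is at least the number of orbits of $T$ under automorphisms and inversion. In particular it is at least $N_{\rm fin}(\Gamma)$.*

Lott's delocalized eta invariants $\eta_h$ [Lo] were known to converge under hypotheses on the group or conjugacy class, or for a sufficiently large spectral gap [CWXY]. Piazza and Schick asked for a divergent example with positive scalar curvature [PS, §3]. There is none.

**Theorem C.** *For every Galois cover of a closed odd-dimensional psc spin manifold, all $\eta_h$ with $h\ne1$ converge, and $\sum_{(h)\neq1}|\eta_h|<\infty$. They are psc bordism invariants.*

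*Let $M$ be as above. Suppose that $m\equiv3\pmod 4$ and $T\ne\emptyset$, or that $m\equiv1\pmod4$ and some element of $T$ is not conjugate to its inverse. Then $\sum_{(h)\ne1}|\eta_h|$ is an unbounded $\mathrm{Diff}(M)$-invariant function on the psc metrics of $M$. Hence there are infinitely many bordism classes modulo $\mathrm{Diff}(M)$, and the moduli space has infinitely many components.*

Theorem A rests on a vanishing theorem for proper actions. Let $\Gamma$ act properly, cocompactly and isometrically on a spin manifold $X$ without boundary, with a lift of the action to the spin structure. Let $h$ have finite order.

The group $Z_h$ acts cocompactly on the fixed set $X^h$, because only finitely many conjugates of $h$ have a fixed point in a given compact set. Choose $\vartheta\in C_c^\infty(X^h)$ whose $Z_h$-translates sum to $1$. A class $c\in H^d(Z_h;\mathbb C)$ determines, through the Borel construction, the class of an invariant closed form $c_X$ on $X^h$. Put
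$$\widehat A_h(X;c)=\int_{X^h}\vartheta\,A_h(X)\wedge c_X .$$

Here $A_h$ is the Atiyah–Segal–Singer form. It is $\widehat A(X^h)$ divided by the $h$-equivariant Chern character of the difference of the normal half-spin bundles, and has coefficients in the orientation bundle. Signs are fixed by the formula [AS]
$$\operatorname{tr}(h\mid\operatorname{ind}D_{\mathcal E})=\int A_h\wedge \operatorname{ch}_h\mathcal E\tag{1}$$
for closed even-dimensional manifolds.

**Theorem D.** *Let $\Gamma$ be finitely generated. If $X$ has an invariant psc metric, then $\widehat A_h(X;c)=0$ for all $h$ of finite order and all $c\in H^*(Z_h;\mathbb C)$.*

For free actions only $h=1$ contributes, and this is the recent theorem of Ma, Wang, Xie, Yu and Zhu [M2], which builds on OpenAI's deformation method [OA]. Theorem A needs exactly the classes with $h\ne1$. For these, Guo and Mathai treated certain products of classes of degree at most two; see [Gu].

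## 2. Shortening many functions

For a metric $g$ and a function $\omega$, put
$$S(g,\omega)=\mathrm{Scal}_g-2\Delta\omega-|d\omega|^2,\qquad \mu=e^\omega\,d\mathrm{vol}_g,$$
where $\Delta=\operatorname{div}\nabla$. Write $\operatorname{div}_\mu$ for divergence with respect to $\mu$. The class $C_b^\infty$ consists of tensors that are bounded together with all their covariant derivatives. A family is *smooth* if it is smooth as a map into every $C_b^k$.

**Proposition 2.1.** *Let $(X^n,g)$ be complete with bounded geometry. Let $G_1,\dots,G_q\in C_b^\infty(X)$ satisfy $|dG_i|\le L$, and let $\delta,\varepsilon>0$. There are a metric $g'\ge g$ and functions $\omega,F_1,\dots,F_q$, all in $C_b^\infty$, with*
$$S(g',\omega)\ge\mathrm{Scal}_g-\delta,\qquad |dF_i|_{g'}\le\varepsilon,\qquad |F_i-G_i|\le C_nL\sqrt{(1+\log q)/\delta}.$$
*For fixed $q,L,\delta,\varepsilon$, the construction commutes with isometries and takes smooth families to smooth families.*

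The estimate and its strategy are due to [OA]: stretch one function at a time, telescope the inverse metrics, and repeat. The weighted formulation appears in [M2]. We give a full proof because equivariance is essential for us.

### Stretching along one function

Fix a smooth odd function $\tau$ with $0<\tau'\le10$, such that $\tau'=q^{-1/2}$ on $[0,\frac1{10}]$ and $\tau'=10$ on $[\frac15,\infty)$. For $p\ge0$ we have $10p\le\tau(p)+2$. Hence
$$0\le\frac{p\tau\tau'}{1+\tau^2}\le2,\qquad \frac p{\sqrt{1+\tau^2}}\le\frac{\sqrt5}{10}<\frac14 .\tag2$$

Given $(g,\omega)$ and a function $u$, put $p=|du|$, $\theta=\arctan\tau(p)$ and $s=\sin\theta$. Define
$$g'=g+\frac{\tau(p)^2}{p^2}du^2,\qquad\omega'=\omega+\log\cos\theta,\qquad v=\frac sp\nabla u,\qquad H=\operatorname{div}_\mu v .$$
These four objects are smooth also where $p=0$. The measure $\mu$ is unchanged, and
$$g'^{-1}=g^{-1}-v\otimes v,\qquad |du|_{g'}\le\tfrac14.\tag3$$

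**Lemma 2.2.** *Where $p>0$, with $e=\nabla u/p$,*
$$S(g',\omega')-S(g,\omega)\ge H^2+2v(H)+(e\theta)^2 .$$

*Proof.* Locally write $g=N^2du^2+\gamma_u$ with $N=1/p$. Let $K$ be the second fundamental form of the level sets, and $d^\top$ the differential along them. The standard formulas are
$$\mathrm{Scal}_g=\mathrm{Scal}_\gamma-2N^{-1}\Delta_\gamma N-2e(\operatorname{tr}K)-(\operatorname{tr}K)^2-|K|^2,$$
$$\Delta\omega=\Delta_\gamma\omega+\langle d^\top\log N,d^\top\omega\rangle+e(e\omega)+(\operatorname{tr}K)\,e\omega .$$
With $B=\operatorname{div}_\mu e=\operatorname{tr}K+e\omega$, they give
$$S(g,\omega)=S(\gamma,\omega+\log N)-|d^\top\log N|^2-|K|^2-(2eB+B^2).$$

Passing to $(g',\omega')$ fixes $\gamma$, $\mu$ and $\omega+\log N$. It multiplies $e$ and $K$ by $\cos\theta$, and replaces $N$ by $N'=N/\cos\theta$. For a function $a$, put
$$\begin{aligned}Q(a)&=2a\,e(\operatorname{div}_\mu(ae))+(\operatorname{div}_\mu(ae))^2\\&=a^2(2eB+B^2)+2B\,e(a^2)+e(e(a^2))-(ea)^2 .\end{aligned}$$
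Then $Q(\sin\theta)+Q(\cos\theta)=Q(1)-(e\theta)^2$, and $Q(\sin\theta)=H^2+2v(H)$. So the difference in the lemma equals
$$H^2+2v(H)+(e\theta)^2+s^2|K|^2+|d^\top\log N|^2-|d^\top\log N'|^2 .$$
Finally, $d\log N'=\big(1-\frac{p\tau\tau'}{1+\tau^2}\big)d\log N$. The factor lies in $[-1,1]$ by (2). ∎

### The equation

For $\lambda>0$, let $b$ be the maximal solution of
$$b'=\lambda zb+\tfrac12b^2+\lambda/q,\qquad b(0)=0 .$$
It is odd, and it satisfies $zb\ge0$ and $b'\ge\lambda/q$.

Write $b(z)=\sqrt\lambda\,\beta(\sqrt\lambda z)$, so that $\beta'=t\beta+\beta^2/2+1/q$. Then $\beta(1)\ge1/q$, and $\beta(t)\ge q^{-1}e^{(t^2-1)/2}$ for $t\ge1$, as long as $\beta$ exists. Once $\beta\ge1$, it blows up within time $2$. Thus $b$ is a diffeomorphism $(-z_*,z_*)\to\mathbb R$, where
$$z_*\le\big(2+\sqrt{1+2\log q}\big)/\sqrt\lambda .\tag4$$

Put $\tilde s=(s^2+1/q)^{1/2}$, which is a smooth function of $du$.

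**Lemma 2.3.** *Let $g$ be complete with bounded geometry, and let $\omega,G\in C_b^\infty$ with $|dG|\le1$. There is a unique $u\in C_b^\infty$ with $\sup|u-G|<z_*$ and*
$$\operatorname{div}_\mu v=\lambda z\tilde s+b(z),\qquad z=u-G.\tag5$$
*It depends smoothly on $(g,\omega,G)$.*

*Proof.* The principal part is $a^{ij}u_{ij}$, where $a$ has the positive eigenvalues $ds/dp$ along $\nabla u$ and $s/p$ orthogonally to it. So the equation is uniformly elliptic when $p$ is bounded.

The zeroth-order coefficient of the linearization is $-(\lambda\tilde s+b')\le-\lambda/q$. By exhaustion, the maximum principle and Schauder estimates, the linearization is an isomorphism $C_b^{k+2,\alpha}\to C_b^{k,\alpha}$. We use Omori's form of the maximum principle: a bounded $C^2$ function approaches its supremum along points where its gradient tends to zero and its Hessian is asymptotically nonpositive.

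The difference of two solutions solves a homogeneous linear equation of the same type, which gives uniqueness. The implicit function theorem gives smooth dependence.

For existence, replace $G$ by $tG$ with $0\le t\le1$. At $t=0$ the solution is $u=0$, and the set of solvable $t$ is open. Closedness follows from two a priori bounds.

First apply the maximum principle to $\pm z$. Along the resulting sequences, $\nabla u-t\nabla G\to0$ and $\limsup(\pm\operatorname{div}_\mu v)\le C_0$, with $C_0$ independent of $t$ and $u$. Hence $|b(z)|\le C_0$ everywhere.

Next put $\phi=p^2/2$. Differentiating (5) along $\nabla u$ and commuting derivatives gives
$$a^{ij}\phi_{ij}=a^{ij}u_{ik}u_{jk}+(\mathrm{Ric}-\nabla^2\omega)(v,\nabla u)+(\lambda\tilde s+b')\big(p^2-t\langle\nabla G,\nabla u\rangle\big)+O(|d\phi|).$$
The last term tends to zero along an Omori sequence for $\phi$. Since $|v|\le1$, we obtain
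$$\sup p\le1+(q/\lambda)\sup|\mathrm{Ric}-\nabla^2\omega|.$$
The interior Hölder gradient estimate [GT, Chapter 13] and Schauder estimates now bound $u$ in every $C_b^k$, uniformly in $t$. Local limits give closedness. ∎

**Lemma 2.4.** *Suppose also that $g\ge g_0$ and $|dG|_{g_0}\le1$. For the solution of (5),*
$$S(g',\omega')\ge S(g,\omega)-5\lambda|v|_{g_0}^2-6\lambda/q .$$

*Proof.* Nothing changes on the interior of $\{p=0\}$. By continuity we may therefore assume $p>0$. Put $a=|e|_{g_0}$, so that $eG\le a\le1$. Equation (5) gives
$$v(H)=s(\lambda\tilde s+b')(p-eG)+\lambda z\,\frac{s^2\cos\theta}{\tilde s}\,e\theta .$$
Insert this in Lemma 2.2 and complete the square in $e\theta$. Since $s^2/\tilde s\le\tilde s$, we get
$$S(g',\omega')-S(g,\omega)\ge 2\lambda zb\,\tilde s+b^2-2s(\lambda\tilde s+b')(a-p)_+ .$$

The equation for $b$ gives $2sb'\le2\lambda zb\,\tilde s+b^2+2\lambda/q$. Also $s\tilde s\le s^2+1/q$. So the loss is at most
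$$2\lambda s^2(a-p)_++4\lambda/q.$$
If $p\le\frac1{10}$, then $s^2\le1/q$. Otherwise $a-p\le a-\frac1{10}\le\frac52a^2$. Since $|v|_{g_0}=sa$, the claim follows in both cases. ∎

*Proof of Proposition 2.1.* Start with $\omega=0$. A *pass* begins with a metric $g_0$ and $q$ functions whose differentials have norm at most $L_j$. Divide the functions by $L_j$. Replace them in order by the solutions of (5) with $\lambda=\lambda_j$, updating $(g,\omega)$ each time. Then multiply back by $L_j$.

The metrics only increase, so by (3) the new differentials have norm at most $L_j/4$. Also by (3), each step lowers the trace of $g^{-1}$ with respect to $g_0$ by $|v|^2_{g_0}$. That trace starts at $n$ and stays positive. By Lemma 2.4, the pass lowers $S$ by at most $(5n+6)\lambda_j$.

Take $L_j=4^{-j}L$ and $\lambda_j=4^{-j}\delta/(10n+12)$ for $j\ge0$, and stop once $L_j\le\varepsilon$. The total loss is less than $\delta$. By (4), the total displacement is at most $2L(2+\sqrt{1+2\log q})/\sqrt{\lambda_0}$. Equivariance and smoothness follow from Lemma 2.3. ∎

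## 3. Proof of Theorem D

We use a parameter manifold, an idea from [CGM] that is also used in [OA, M2]. The new difficulty is that Proposition 2.1 processes the functions in a fixed order, so it destroys symmetries that permute them. We therefore use functions that are individually $h$-invariant, and recover an equivariant map to a Rips complex from them.

Let $n=\dim X$ and $\mathrm{Scal}\ge\sigma>0$. Let $h$ have order $k$, and put $C=\langle h\rangle$ and $Z=Z_h$. The form $A_h$ is even and $X^h$ has even codimension. So we may assume $d=\deg c\equiv n\pmod2$.

### Step 1. Scales

Give $\Gamma$ a left-invariant word metric, with balls $B_r$. Let $\mathcal P_r$ be the Rips complex of probability measures on $\Gamma$ whose support has diameter at most $r$.

Choose $0\le f_1\in C_c^\infty(X)$ whose translates $f_\gamma(x)=f_1(\gamma^{-1}x)$ sum to $1$. They define a proper equivariant map $f\colon X\to\mathcal P_{r_0}$ for some $r_0\geq1$. Fix $L>r_0\sup\sum_\gamma|df_\gamma|$. If $\phi$ is a bounded $1$-Lipschitz function on $\Gamma$, then $\sum\phi(\gamma)f_\gamma$ lies in $C_b^\infty$ and its differential has norm at most $L$.

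For an integer $R\ge r_0$, put
$$r=23kR,\qquad D_0=|B_r|,\qquad q=(N+1)|B_{11R}|,$$
where $N\in\{2D_0+3,\,2D_0+4\}$ makes $n+N$ even. Balls grow at most exponentially, so $\log q=O(R)$. Fix $R$ so large that
$$C_nL\sqrt{4(1+\log q)/\sigma}\le R.\tag6$$

### Step 2. Reduction to a compactly supported index

The $(D_0+1)$-skeleton of a countable model of $BZ$ is homotopy equivalent to a locally finite simplicial complex of dimension at most $D_0+1$. Let $U\subset\mathbb R^N$ be an open regular neighbourhood of this complex. Then $\pi_1U=Z$, and the universal cover $\widetilde U$ is $D_0$-connected. Put
$$\mathcal X=(X\times\widetilde U)/Z,\qquad E=(\mathcal P_r\times\widetilde U)/Z .$$
Since $C$ commutes with $Z$, it acts on both spaces through the first factor. Thus $\mathcal X$ is an even-dimensional spin $C$-manifold, and $f$ induces a proper $C$-map $\bar f\colon\mathcal X\to E$.

The fixed set $Q=\mathcal P_r^h$ is a simplicial complex of dimension at most $D_0$. Its vertices are the $C$-orbits of diameter at most $r$. The group $Z$ acts properly and cocompactly on $Q$, and $E^h=(Q\times\widetilde U)/Z$.

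**Claim.** *There is a closed compactly supported form $\alpha$ of degree $N+d$ on $E^h$ whose integral along $\widetilde U$ represents $c$ on $Q$.*

Each module $C_c^j(Q;\mathbb C)$ of finitely supported cochains is a sum of modules induced from finite subgroups. It is therefore projective over $\mathbb CZ$.

Let $I$ be the kernel of integration $\Omega_c^*(\widetilde U)\to\mathbb C[-N]$. Poincaré duality gives $H^i(I)=0$ for $i\ge N-D_0$. So $C_c^*(Q)\otimes_ZI$ has no cohomology in degrees at least $N$. Consequently integration induces a surjection
$$H^{N+d}\big(C_c^*(Q)\otimes_Z\Omega_c^*(\widetilde U)\big)\to H^d\big(C_c^*(Q)_Z\big)\cong H^d\big(C^*(Q)^Z\big),$$
where the last isomorphism sums over translates. Take a preimage of $c$, replace cochains by their Whitney forms, and sum over $Z$. This proves the claim.

Whitney forms are polynomial in the barycentric coordinates, so $\bar f^*\alpha$ is smooth. Since $U$ is flat, Fubini's theorem gives
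$$\widehat A_h(X;c)=\pm\int_{\mathcal X^h}A_h(\mathcal X)\wedge\bar f^*\alpha .$$

Use $K$-theory with compact supports. By Segal's localization theorem [Se, §4], restriction $K^0_C(E)\to K^0_C(E^h)$ becomes an isomorphism after inverting the virtual characters that do not vanish at $h$. Hence
$$\operatorname{ch}_h\colon K^0_C(E)\otimes\mathbb C\to H_c^{\rm ev}(E^h;\mathbb C)$$
is onto. It therefore suffices to prove, for each $\xi\in K_C^0(E)$, that
$$\int_{\mathcal X^h}A_h(\mathcal X)\wedge\operatorname{ch}_h(\bar f^*\xi)=0.\tag7$$

Write $\xi=[\Pi]-[\Pi_0]$. Here $\Pi$ is an equivariant map from $E$ to the orthogonal projections of a finite-dimensional unitary $C$-representation. It equals the constant $\Pi_0$ outside a compact set. By approximation, averaging and functional calculus, we may assume that $\Pi$ is locally a smooth function of $y\in\widetilde U$ and finitely many barycentric coordinates.

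### Step 3. An equivariant map with small derivative

Colour the $C$-orbits in $\Gamma$ greedily with $|B_{11R}|$ colours, so that distinct orbits of one colour are more than $11R$ apart. Let $\Gamma_i$ be the union of the orbits of colour $i$. Define the $C$-invariant functions
$$G_i(x)=\sum_\gamma f_\gamma(x)\min\{d(\gamma,\Gamma_i),10R\}.$$

A *cluster* is an equivalence class in $\Gamma_i$ for the relation generated by $d\le11R$. Each cluster lies in one $C$-orbit, so its diameter is at most $11R(k-1)$.

Suppose $G_i(x)<5R$. The points of $\Gamma_i$ within distance $5R$ of $\operatorname{supp}f(x)$ form a nonempty set of diameter at most $11R$. This set lies in one cluster. Let $m_i(x)$ be the uniform probability measure on that cluster.

The map $m_i$ is $C$-equivariant. It is locally constant on $\{G_i<5R\}$, because $\operatorname{supp}f(x')\supset\operatorname{supp}f(x)$ for $x'$ near $x$. The support of $m_i(x)$ lies within $11kR$ of $\operatorname{supp}f(x)$.

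Cover $U$ by open sets $U_0,\dots,U_N$ over which $\widetilde U$ is trivial. For example, triangulate $U$ and let $U_j$ be the disjoint union of the open stars of barycentres of $j$-simplices in the barycentric subdivision. Choose locally constant equivariant maps $\zeta_j\colon\widetilde U|_{U_j}\to Z$. Choose smooth functions $w_j\colon U\to[0,1]$ supported in $U_j$, with $\max_jw_j=1$. Put
$$G_{ij}(x,y)=10R\,(1-w_j(y))+w_j(y)\,G_i(\zeta_j(y)^{-1}x).$$
These $q$ functions are invariant under the diagonal $Z$-action and under $C$ acting on $x$.

For each $y$, apply Proposition 2.1 with $\delta=\sigma/4$ and a number $\varepsilon$ to be chosen. We obtain smooth families $g'_y$, $\omega_y$ and $F_{ij}(\cdot,y)$ with the same two invariances. By (6), $|F_{ij}-G_{ij}|\le R$.

Fix a smooth $\chi\colon\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,2R]$ and $0$ on $[3R,\infty)$. Define
$$\Phi(x,y)=\frac{\sum_{i,j}\chi(F_{ij}(x,y))\;\zeta_j(y)\,m_i(\zeta_j(y)^{-1}x)}{\sum_{i,j}\chi(F_{ij}(x,y))}.$$

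On the support of $\chi(F_{ij})$ we have $G_{ij}\le4R$. There $w_j(y)>0$ and $G_i(\zeta_j^{-1}x)\le4R$, so each term is defined and smooth.

The denominator is at least $1$. Indeed, choose $j$ with $w_j(y)=1$, and let $i$ be the colour of a point of $\operatorname{supp}f(\zeta_j^{-1}x)$. Then $G_{ij}\le r_0\le R$, so $F_{ij}\le 2R$. It follows that
$$\sum_\gamma|d_X\Phi_\gamma|_{g'_y}\le2q\|\chi'\|_\infty\,\varepsilon.\tag8$$

The set $\operatorname{supp}\Phi(x,y)\cup\operatorname{supp}f(x)$ has diameter at most $22kR+r_0\le r$. So $\Phi$ induces a $C$-map $\bar\Phi\colon\mathcal X\to E$ over $U$. Linear interpolation is a $C$-homotopy from $\bar f$ to $\bar\Phi$. It is proper, because all supports stay within distance $r$ of $\operatorname{supp}f(x)$. Thus
$$\bar f^*\xi=[\mathcal E_1]-[\mathcal E_0],\qquad\mathcal E_1=\operatorname{im}(\Pi\circ\bar\Phi),\quad\mathcal E_0=\operatorname{im}\Pi_0 .$$
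Give these bundles their projection connections. They agree outside the compact invariant set $K=\bar\Phi^{-1}(\operatorname{supp}(\Pi-\Pi_0))$.

### Step 4. Vanishing

Let $U'\subset U$ be a compact neighbourhood of the projection of $\operatorname{supp}(\Pi-\Pi_0)$. Give $\mathcal X$ the metric $g_t=g'_y+t^2dy^2$ and the weight $\omega(x,y)=\omega_y(x)$. For fixed $\varepsilon$,
$$S(g_t,\omega)=S(g_y',\omega_y)+O(t^{-2})$$
uniformly over $U'$.

The twisting term $\mathcal R$ in the Lichnerowicz formula for $\mathcal E_1$ is bounded by a constant times $|d(\Pi\circ\bar\Phi)|^2$. By (8), this derivative is at most $C'\varepsilon+O(t^{-1})$, with $C'$ independent of $\varepsilon$.

Put $a=\sqrt\sigma/4$. Choose first $\varepsilon$ small and then $t$ large, so that:

* $|\mathcal R|\le\sigma/32$ everywhere;
* $S(g_t,\omega)\ge\sigma/2$ over $U'$;
* the closed $\pi/(2a)$-neighbourhood $K'$ of $K$ is compact and lies over $U'$.

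The last condition can be met because $g'_y\ge g$ and $X$ is complete.

Double a compact smooth invariant domain containing $K'$ in its interior. This gives a closed spin $C$-manifold. Extend the metric and the weight invariantly from a neighbourhood of $K'$, and extend both bundles by $\operatorname{im}\Pi_0$.

Following the long neck argument of [Ce], put
$$\mathcal B=\begin{pmatrix}D_{\mathcal E_1}&\psi\\ \psi&-D_{\mathcal E_0}\end{pmatrix},\qquad\psi=\min\{a\tan(a\,d(\cdot,K)),\,\psi_0\}.$$
Here $\psi=\psi_0$ where $d(\cdot,K)\ge\pi/(2a)$, and the constant $\psi_0>0$ satisfies $\psi_0^2>\sup|S|/4$. The function $\psi$ is invariant and Lipschitz, vanishes on $K$, and satisfies $|d\psi|\le a^2+\psi^2$. With the grading reversed on the second summand, $\mathcal B$ is odd and has equivariant index $\operatorname{ind}D_{\mathcal E_1}-\operatorname{ind}D_{\mathcal E_0}$.

For a twisted spinor $\phi$, expanding $\int|\nabla\phi-\frac12d\omega\otimes\phi|^2\ge0$ gives
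$$\int\big(|\nabla\phi|^2+\tfrac14\mathrm{Scal}\,|\phi|^2\big)\ge\tfrac14\int S|\phi|^2.$$
Therefore
$$\|\mathcal B\phi\|^2\ge\int\big(\tfrac14S-|\mathcal R|+\psi^2-|d\psi|\big)|\phi|^2 .$$
On $K'$ the bracket is at least $\sigma/8-\sigma/32-\sigma/16>0$. Elsewhere it equals $S/4+\psi_0^2>0$. So the equivariant index vanishes, and (1) gives (7). ∎

## 4. Proofs of Theorem A and Corollary B

We use lens spaces and lens space bundles as in [BG], and cap them off to obtain proper actions as in [XYZ].

### The map $\Lambda$

Let $Y_2$ be the unit ball in $\mathbb C^2$. Let $Y_3$ be the unit disc bundle of $\mathcal O(2)\oplus\mathcal O$ over $\mathbb CP^1$. The circle acts on the fibres by $\operatorname{diag}(w,w^{-1})$, freely away from the zero section. The determinant of the tangent bundle has an equivariant square root, so the action lifts to the spin structure.

A torpedo metric on the fibres, with a large metric on the base for $Y_3$, gives an invariant psc metric that is a product near the boundary.

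For $l=s+2j$ with $s\in\{2,3\}$, put $Y_l=Y_s\times(K3)^j$, with Ricci-flat $K3$ factors. This manifold has dimension $2l$.

For $w=e^{2\pi ix}$ with $0<x<1$, the fixed point integrals of $Y_2$ and $Y_3$ are, up to fixed signs,
$$\frac1{4\sin^2\pi x}\qquad\text{and}\qquad\int_{\mathbb CP^1}\frac{1}{2\sinh(\frac{c_1}2+\pi ix)\cdot2\sinh(-\pi ix)}=\frac{i\cos\pi x}{4\sin^3\pi x},$$
where $c_1=c_1(\mathcal O(2))$. Since $\widehat A(K3)\neq0$, the partial fraction expansions of these functions give
$$\int_{Y_l^w}A_w(Y_l)=\kappa_l\,e_s(x),\qquad e_s(x)=\sum_{\nu\in\mathbb Z}(x+\nu)^{-s},\qquad\kappa_l\ne0.\tag9$$

Let $h\in T$ have order $k$, and let $\mu_k$ be the group of $k$-th roots of unity. Consider the homomorphism
$$\mu_k\times Z_h\to\Gamma,\qquad(e^{2\pi it/k},z)\mapsto h^tz.$$
For a closed stably framed $d$-manifold $\Sigma\to BZ_h$, it gives a map $(\partial Y_l/\mu_k)\times\Sigma\to B\Gamma$. The product metric has positive scalar curvature when $\Sigma$ is scaled up, and the same holds for bordisms of $\Sigma$.

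Rational framed bordism is rational homology. So for $m=2l-1+d$ we obtain linear maps $H_d(Z_h;\mathbb Q)\to\mathrm{Pos}_m(\Gamma)\otimes\mathbb Q$. They are compatible with conjugation and with injective homomorphisms. They land in $\mathcal K_m(\Gamma)\otimes\mathbb Q$, because $\Omega_{2l-1}^{\rm spin}(B\mu_k)$ is finite.

Define $\Lambda$ by restricting these maps to the $(-1)^l$-eigenspace of $\mathcal H_{m+1-2l}$ and summing over $l\ge2$. Its domain is $V_m(\Gamma)$.

Define an endomorphism of the $\Gamma$-module $\mathbb C[T]$ by
$$\Theta_s(h)=\frac1k\sum_{t=1}^{k-1}e_s(t/k)\,h^t,\qquad k=\operatorname{ord}h .$$

**Lemma 4.1.** *The map induced by $\Theta_s$ is injective on the $(-1)^s$-eigenspace of $\mathcal H_d\otimes\mathbb C$.*

*Proof.* Decompose $\mathcal H_d\otimes\mathbb C$ by the order $k$ of the torsion element. The map $\Theta_s$ does not increase orders, so it suffices to treat its diagonal blocks.

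The group $(\mathbb Z/k)^\times$ acts on the order $k$ part by $h\mapsto h^t$. On the given eigenspace, only characters with $\chi(-1)=(-1)^s$ occur. On the $\chi$-isotypic part, the diagonal block is multiplication by
$$\frac1k\sum_{t\in(\mathbb Z/k)^\times}\chi(t)e_s(t/k)=2k^{s-1}\sum_{\nu\ge1}\frac{\chi(\nu)}{\nu^s}.$$
This is nonzero by the Euler product, since $s\ge2$. ∎

### Injectivity

Both sides commute with directed unions of subgroups, so we may assume that $\Gamma$ is finitely generated.

Suppose $\Lambda(x)=0$, where $x=\sum_l x_l$ and $x_l$ has degree $m+1-2l$. After multiplying $x$ by a positive integer, we can represent it by finitely many triples $(l_i,h_i,\Sigma_i)$ such that
$$\bigsqcup_i(\partial Y_{l_i}/\mu_{k_i})\times\Sigma_i$$
bounds a compact psc spin manifold $W$ over $B\Gamma$. We choose the metrics on the $\Sigma_i$ large enough that $Y_{l_i}\times\Sigma_i$ has positive scalar curvature.

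The $\Gamma$-cover of the $i$-th boundary piece also bounds
$$X_i=\Gamma\times_{\mu_{k_i}\times Z_{h_i}}(Y_{l_i}\times\widetilde\Sigma_i),$$
where $\widetilde\Sigma_i$ is the $Z_{h_i}$-cover. This is a spin manifold, because $\mu_{k_i}\times Z_{h_i}$ acts freely and properly on $\Gamma\times\widetilde\Sigma_i$. Glue the $X_i$ to the $\Gamma$-cover of $-W$. The result is a proper cocompact psc spin $\Gamma$-manifold $X$.

Fix $l=s+2j$ and $d=m+1-2l$. A linear functional $c$ on $\mathcal H_d\otimes\mathbb C$ is a conjugation-compatible family of classes $c_h\in H^d(Z_h;\mathbb C)$. The sum $\sum_{(h)\subset T}\widehat A_h(X;c_h)$ is an integral over the orbifold
$$\{(h,p)\in T\times X: hp=p\}/\Gamma=\bigsqcup_i\ \bigsqcup_{1\ne w\in\mu_{k_i}}[Y_{l_i}^w/\mu_{k_i}]\times\Sigma_i .$$

On the component with $w=e^{2\pi it/k_i}$, the class $c$ is the pullback of $c_{h_i^t}$ from $\Sigma_i$, because $B\mu_{k_i}$ is rationally acyclic. The total $\widehat A$-class of $\Sigma_i$ is $1$. So (9) gives
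$$\sum_{(h)\subset T}\widehat A_h(X;c_h)=\sum_{i:\,l_i=l}\frac{\kappa_l}{k_i}\sum_{t=1}^{k_i-1}e_s(t/k_i)\,\langle c_{h_i^t},[\Sigma_i]\rangle=\kappa_l\langle c,\Theta_sx_l\rangle .$$
The left side vanishes by Theorem D. Since $c$ is arbitrary, $\Theta_sx_l=0$. Lemma 4.1 gives $x_l=0$.

### Coinvariants

We use a semidirect product, as in [XY]. Suppose
$$\Lambda(x)=\sum_{i=1}^a(\alpha_{i*}y_i-y_i),\qquad\alpha_i\in A.$$
Let $F$ be the free group on $\alpha_1,\dots,\alpha_a$, and put $\Gamma'=\Gamma\rtimes F$. Inner automorphisms act trivially on $\mathrm{Pos}_m(\Gamma')$, so $\Lambda(x)$ maps to zero there. By naturality and injectivity for $\Gamma'$, the element $x$ maps to zero in $V_m(\Gamma')$.

The groups $\Gamma$ and $\Gamma'$ have the same torsion elements. Since $F$ is free, the Hochschild–Serre spectral sequence has two columns. Hence
$$H_d(\Gamma;\mathbb Q[T])_F\to H_d(\Gamma';\mathbb Q[T])$$
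is injective. It commutes with inversion. So $x$ vanishes in $V_m(\Gamma)_F$, and therefore in $V_m(\Gamma)_A$. This proves Theorem A. ∎

*Proof of Corollary B.* Stolz's exact sequence gives
$$\mathrm{Pos}_{m+1}(\Gamma)\to\Omega^{\rm spin}_{m+1}(B\Gamma)\to P(M)\xrightarrow{\partial}\mathcal K_m(\Gamma)\to0,$$
where $\partial[g]=[M,g]-[M,g_0]$ and $g_0$ is the base metric.

The higher $\widehat A$-classes map $\Omega^{\rm spin}_{m+1}(B\Gamma)\otimes\mathbb Q$ onto $\bigoplus_{j\ge0}H_{m+1-4j}(\Gamma;\mathbb Q)$, as the products $\Sigma\times(K3)^j$ show. They vanish on psc manifolds, by [M2] or by Theorem D with $h=1$. Together with Theorem A, this proves (1).

For a spin diffeomorphism $\varphi$, the class $[M,\varphi^*g]$ is the image of $[M,g]$ under an element of $A$. So $\partial$ induces a homomorphism $\widetilde P(M)\to\mathrm{Pos}_m(\Gamma)_A$. By Theorem A, $\mathcal K_m(\Gamma)$ contains a free abelian subgroup of rank $\dim V_m(\Gamma)_A$ that injects into $\mathrm{Pos}_m(\Gamma)_A$. Letting it act on $[M,g_0]$ proves (2).

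If $m\equiv3\pmod4$, then $\mathcal H_0^+$ is a summand of $V_m(\Gamma)$. Its $\operatorname{Aut}\Gamma$-coinvariants have the orbits in (3) as a basis. Elements of different orders lie in different orbits. ∎

## 5. Proof of Theorem C

Let $D$ be the Dirac operator on a $\Gamma$-cover of a closed odd-dimensional psc spin manifold $M$. Up to the convention $h\leftrightarrow h^{-1}$,
$$\eta_h(M)=\frac1{\sqrt\pi}\int_0^\infty\!\!\int_M\sum_{\gamma\in(h)}\operatorname{tr}(\gamma De^{-tD^2})(x,x)\,dx\,\frac{dt}{\sqrt t}.$$

**Convergence.** Consider more generally a $\Gamma$-cover of a spin manifold that is closed or has cylindrical ends, with $\mathrm{Scal}\ge\sigma>0$.

On bounded time intervals, the heat kernel and its derivatives satisfy Gaussian bounds [CGT]. Orbits grow at most exponentially, and $d(x,\gamma x)$ has a positive lower bound for $\gamma\ne1$. So on such intervals the sums over $\gamma\neq1$ below converge uniformly, together with their derivatives. They tend to zero as $t\to0$.

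For large times, the Lichnerowicz formula and semigroup domination [HSU] give
$$|e^{-tD^2}(x,y)|\le e^{-\sigma t/4}p_t(x,y),$$
where $p_t$ is the scalar heat kernel of the cover. (Heat kernel estimates were used for a related purpose in [M1].) The sum $\sum_\gamma p_t(x,\gamma y)$ is the scalar heat kernel of the base, which is uniformly bounded for $t\ge\frac12$.

For $t\ge1$, write $De^{-tD^2}=De^{-D^2/2}\,e^{-(t-1/2)D^2}$. The kernel of the first factor has uniformly bounded $L^1$-norm in each variable. Altogether,
$$\sum_{\gamma\ne1}|(\gamma D^je^{-tD^2})(x,x)|\le Ce^{-\sigma t/4}\qquad(t>0,\ j=0,1),\tag{10}$$
uniformly in $x$. This proves convergence and summability.

**Bordism invariance.** Let $M=\partial W$, with $W$ a compact psc spin manifold over $B\Gamma$. Attach the cylinder $M\times[0,\infty)$, and now let $D$ be the Dirac operator on the cover of the result. For $h\ne1$, define a function and a vector field on the base by
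$$f_t(x)=\sum_{\gamma\in(h)}\operatorname{str}(\gamma e^{-tD^2})(x,x),\qquad\langle J_t(x),e\rangle=\sum_{\gamma\in(h)}\operatorname{str}\big(c(e)(\gamma De^{-tD^2})(x,x)\big),$$
where $c(e)$ is Clifford multiplication.

For an odd operator $\mathcal Q$ with smooth kernel, $\operatorname{str}(D\mathcal Q+\mathcal QD)(x,x)$ is the divergence of $e\mapsto\operatorname{str}(c(e)\mathcal Q(x,x))$. Taking $\mathcal Q=\gamma De^{-tD^2}$ gives $\partial_tf_t=-\frac12\operatorname{div}J_t$.

Integrate over $W\cup(M\times[0,r])$ and over $0<t<\infty$. Since $f_t\to0$ uniformly at both ends of the time interval,
$$\int_0^\infty\!\!\int_{M\times\{r\}}\langle J_t,\partial_r\rangle\,dx\,dt=0 .$$

Let $r\to\infty$. For fixed $t$, finite propagation speed and the Gaussian bounds show that the integrand tends to its value on the full cylinder. That value is
$$\pm\frac{2}{\sqrt{4\pi t}}\sum_{\gamma\in(h)}\operatorname{tr}(\gamma D_Me^{-tD_M^2})(x,x).$$
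Dominated convergence, justified by (10), gives $\eta_h(M)=0$. So $\eta=(\eta_h)$ is a homomorphism from $\mathrm{Pos}_m(\Gamma)$ to the summable functions on the nontrivial conjugacy classes.

**Unboundedness.** For the universal cover, $\|\eta\|_1$ depends only on the Riemannian manifold. Indeed, changing the identification of $\pi_1M$ with $\Gamma$ permutes the $\eta_h$. Changing the orientation or the spin structure changes only their signs. So $\|\eta\|_1$ is $\mathrm{Diff}(M)$-invariant.

Write $m=2l-1$ with $l=s+2j$ as before. The hypothesis says precisely that the $(-1)^l$-eigenspace of $\mathcal H_0$ contains some $x\ne0$.

The $\Gamma$-cover of $\partial Y_l/\mu_k$ associated with $h$ is a disjoint union of copies of $\partial Y_l$. So its invariant is
$$\eta=\frac1k\sum_{t=1}^{k-1}\eta(w^t,\partial Y_l)\cdot(h^t),\qquad w=e^{2\pi i/k},$$
where $\eta(w^t,\partial Y_l)$ is the ordinary equivariant eta invariant.

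Since $Y_l$ has positive scalar curvature, its equivariant Atiyah–Patodi–Singer index and the kernel on its boundary vanish. By Donnelly's theorem [Do], $\eta(w^t,\partial Y_l)$ is twice the fixed point integral (9), up to a fixed sign. Hence
$$\eta(\Lambda x)=\pm2\kappa_l\Theta_sx,$$
which is nonzero by Lemma 4.1.

So there is $y\in\mathcal K_m(\Gamma)$ with $\eta(y)\ne0$. Choose psc metrics $g_\nu$ on $M$ with $[M,g_\nu]=[M,g_0]+\nu y$. Then $\|\eta(g_\nu)\|_1\to\infty$. Isotopic metrics are bordant, so $\|\eta\|_1$ is locally constant and separates infinitely many components of the moduli space. ∎

## References

[AS] M. Atiyah, I. Singer, *The index of elliptic operators III*, Ann. of Math. 87 (1968).

[BG] B. Botvinnik, P. Gilkey, *The eta invariant and metrics of positive scalar curvature*, Math. Ann. 302 (1995).

[BZ] N. Bárcenas, R. Zeidler, *Positive scalar curvature and low-degree group homology*, Ann. K-Theory 3 (2018).

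[Ce] S. Cecchini, *A long neck principle for Riemannian spin manifolds with positive scalar curvature*, Geom. Funct. Anal. 30 (2020).

[CGM] A. Connes, M. Gromov, H. Moscovici, *Group cohomology with Lipschitz control and higher signatures*, Geom. Funct. Anal. 3 (1993).

[CGT] J. Cheeger, M. Gromov, M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982).

[CWXY] X. Chen, J. Wang, Z. Xie, G. Yu, *Delocalized eta invariants, cyclic cohomology and higher rho invariants*, arXiv:1901.02378.

[Do] H. Donnelly, *Eta invariants for G-spaces*, Indiana Univ. Math. J. 27 (1978).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[Gu] H. Guo, *Higher localised Â-genera: a note on disconnected fixed-point sets*, arXiv:2610.07833.

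[HSU] H. Hess, R. Schrader, D. Uhlenbrock, *Domination of semigroups and generalization of Kato's inequality*, Duke Math. J. 44 (1977).

[Lo] J. Lott, *Delocalized L²-invariants*, J. Funct. Anal. 169 (1999).

[M1] Q. Ma, J. Wang, Z. Xie, G. Yu, B. Zhu, *Gromov's simplicial volume vanishing conjecture for positive scalar curvature*, arXiv:2606.29135.

[M2] Q. Ma, J. Wang, Z. Xie, G. Yu, B. Zhu, *Positive scalar curvature and higher Â-genera*, arXiv:2612.11678.

[OA] OpenAI, *Positive scalar curvature forces rational inessentiality*, preprint, September 2026, github.com/openai/math.

[PS] P. Piazza, T. Schick, *Groups with torsion, bordism and rho-invariants*, arXiv:math/0604319.

[PSZ] P. Piazza, T. Schick, V. F. Zenobi, *Mapping analytic surgery to homology, higher rho numbers and metrics of positive scalar curvature*, arXiv:1905.11861.

[Se] G. Segal, *Equivariant K-theory*, Publ. Math. IHÉS 34 (1968).

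[WY] S. Weinberger, G. Yu, *Finite part of operator K-theory for groups finitely embeddable into Hilbert space and the degree of nonrigidity of manifolds*, Geom. Topol. 19 (2015).

[XY] Z. Xie, G. Yu, *Higher rho invariants and the moduli space of positive scalar curvature metrics*, arXiv:1310.1136.

[XYZ] Z. Xie, G. Yu, R. Zeidler, *On the range of the relative higher index and the higher rho-invariant for positive scalar curvature*, arXiv:1712.03722.
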